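\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Cat}{\mathrm{Cat}_{\infty}}
\newcommand{\Rex}{\mathrm{Cat}^{\mathrm{rex}}_{*}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator*{\colim}{colim}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1:} }{\hfill$\Box$\par\medskip}

\begin{document}

\title{\textbf{On $K$-theory and finite diagrams}}
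\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To\"en and Vezzosi proved that the $K$-theory spectrum of a good Waldhausen category is determined by its simplicial localization. We show that it is already determined by the sets of weak equivalence classes of diagrams indexed by finite posets, hence by the derivator on finite direct categories. This is strictly less information, since inequivalent stable $\infty$-categories can have equivalent derivators on such categories. In the opposite direction, for every $n\geq 1$ the group $K_n$ is not determined by the homotopy $n$-category, so that a bound of Raptis is optimal. In particular $K_1$ is not an invariant of triangulated categories. We also disprove the comparison conjecture of Maltsiniotis.
\end{abstract}

\medskip

\textsf{Key words:} $K$-theory, simplicial localization, derivators, triangulated categories.

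\textsf{MSC-class:} 19D10, 18G80, 18N60.

\tableofcontents

\section{Introduction}

Schlichting \cite{sch} found two Waldhausen categories with equivalent triangulated homotopy categories and different $K$-groups. To\"en and Vezzosi \cite{tv} then showed that the simplicial localization $L^HC$ retains what the homotopy category loses: two good Waldhausen categories with equivalent simplicial localizations have equivalent $K$-theory spectra. Goodness was later weakened to the existence of factorizations and a saturation condition, by Blumberg and Mandell \cite{bm} and by Cisinski \cite{ci1}, and $K$-theory is now defined directly on $\infty$-categories \cite{bgt,ba2}. All these results use the whole of $L^HC$. The question studied here is how much of it is needed.

\medskip

\textbf{Finite diagrams.} We work with \emph{admissible} Waldhausen categories, defined at the end of this Introduction. They include the good ones. For such a category $C$ and a finite poset $P$, put
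$$\Pi_C(P):=\{\text{isomorphism classes of objects of }\Ho(C^P)\}.$$
This is a presheaf of sets on the category of finite posets and monotone maps.

\begin{thm}\label{A}\emph{(See Theorem \ref{main} and Corollary \ref{wald})}
Let $C$ and $D$ be admissible Waldhausen categories. If the presheaves $\Pi_C$ and $\Pi_D$ are isomorphic, then the spectra $K(C)$ and $K(D)$ are equivalent. The same holds for every invariant with values in spectra which commutes with filtered colimits, such as nonconnective $K$-theory or $THH$.
\end{thm}

An equivalence $L^HC\simeq L^HD$ implies the hypothesis. The hypothesis itself does not even imply $\Ho(C)\simeq\Ho(D)$ (Example \ref{matrix}). The proof does not produce a functor from $C$ to $D$. It produces a weak map in the sense of Adams \cite{ad}, and only among spectra is this realized by a true map.

\medskip

\textbf{Derivators.} In this paper the derivator $\DD_C$ is the $2$-functor $I\mapsto \Ho(C^I)$ on \emph{finite direct} categories, as in \cite{mal,mr1}. It determines $\Pi_C$, so we obtain a precise form of a suggestion made in \cite[\S 7]{tv}.

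\begin{cor}\label{B}\emph{(See Corollary \ref{wald})}
If $\DD_C$ and $\DD_D$ are equivalent, then $K(C)\simeq K(D)$. The groups $K_i(C)$ are functorial for cocontinuous morphisms of derivators.
\end{cor}

The closest earlier results need more data. Renaudin \cite{re} and Arlin \cite{ar} recover a homotopy theory from its derivator on \emph{all small} categories. Muro and Raptis \cite{mr2} recover $K(C)$ from a strict model of $\DD_C$, by a construction which is not invariant under equivalences of derivators. Garkusha \cite{ga} observed that the obstruction of \cite[\S 7]{tv} leaves open whether the $K$-groups can be recovered. Corollary \ref{B} cannot be proved by reconstructing $L^HC$:

\begin{thm}\label{C}\emph{(See Theorem \ref{phantom})}
There are inequivalent small stable $\infty$-categories whose derivators are equivalent.
\end{thm}

Arlin \cite{ar} had conjectured that an equivalence of prederivators on finite direct categories need not come from a functor. Our examples are necessarily uncountable (Proposition \ref{count}).

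Nor does Corollary \ref{B} follow from the $K$-theory of derivators defined by Maltsiniotis \cite{mal}, who conjectured that it agrees with Quillen's for exact categories. This holds for $K_0$ and $K_1$ \cite{mal,mu}, and it is incompatible with his localization conjecture \cite{mr1}. We show that it fails for $K_2(\Z/4)$ (Proposition \ref{malt}).

\medskip

\textbf{Truncations.} Another way to forget information is to pass to the homotopy $n$-category $\h_n\C$, whose mapping spaces are the $(n-1)$-truncations of those of $\C$. Confirming a conjecture of Antieau \cite{an} for connective $K$-theory, Raptis \cite{ra} proved that $K_i(\C)$ is determined for $i\leq n-1$ by $\h_n\C$ together with the images of the cocartesian squares. For $n\geq 2$ these squares are determined by $\h_n\C$ (Section \ref{sn}). The range cannot be improved for any $n$.

\begin{thm}\label{D}\emph{(See Theorems \ref{kn} and \ref{k1})}
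For every $n\geq 1$ there are small stable $\infty$-categories $\C$ and $\C'$ such that $\h_n\C\simeq\h_n\C'$, the triangulated categories $\Ho(\C)$ and $\Ho(\C')$ are equivalent, and $K_n(\C)\not\cong K_n(\C')$.
\end{thm}

Thus for $i\geq1$ the first truncation which determines $K_i$ is $\h_{i+1}$. Moreover $K_0$ is the only group $K_i$, $i\geq 0$, determined by the triangulated category. The examples of \cite{sch} are told apart in degrees $3$, $4$ or $5$, depending on the prime (see \cite{mr1}).

\medskip

\textbf{What is not proved here.} We only consider derivators which come from a homotopy theory, and do not define $K$-groups for an abstract derivator. The equivalence of Theorem \ref{A} is canonical only up to phantom maps. Theorem \ref{D} says nothing about negative $K$-groups, and for $n\geq2$ the equivalence of $n$-categories is not claimed to commute with suspension on all of $\h_n$.

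\medskip

\textbf{Organization of the paper.} Section 2 shows that weak maps of $\infty$-categories can be read off from finite posets. Section 3 proves the main theorem, and Section 4 compares its hypothesis with an equivalence of localizations. Sections 5 and 6 prove Theorem \ref{D} for $n\geq 2$ and for $n=1$. Section 7 treats the comparison conjecture. Sections 5, 6 and 7 are independent of Sections 2--4.

\medskip

\textbf{Conventions and review.} Our Waldhausen categories are small and have cofibrations, so those of \cite{tv} should be replaced by their opposites. We call $C$ \emph{admissible} if every morphism is a cofibration followed by a weak equivalence, and every morphism invertible in $\Ho(C)$ is a weak equivalence. These are the strongly saturated derivable categories of \cite{ci1}. Let $LC$ be the $\infty$-category associated with $L^HC$. For admissible $C$ we use the following facts (\cite[\S\S 7.5--7.6]{ci2}, \cite{ci1,bm,ba2}).
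\begin{itemize}
\item $LC$ is pointed and has finite colimits, and $K(C)\simeq K(LC)$.
\item For a finite direct category $I$, the natural functor $\Ho(C^I)\to\Ho(\Fun(I,LC))$ is an equivalence.
\end{itemize}
Every small pointed $\infty$-category with finite colimits has such a model, by the construction of \cite[\S5]{tv}. We therefore work with $\infty$-categories \cite{htt,ha}.

We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $[X,Y]=\pi_0\Map(X,Y)$. The $\infty$-category $\Cat$ of small $\infty$-categories is compactly generated, and finite simplicial sets give compact objects. Let $\Rex$ be the $\infty$-category of small pointed $\infty$-categories with finite colimits, and functors preserving finite colimits. It is presentable, and its limits and filtered colimits are computed in $\Cat$. A functor is \emph{finitary} if it preserves filtered colimits. The functor $K:\Rex\to\Sp$ is finitary. It satisfies additivity, and takes the Verdier sequence of a thick subcategory to a cofiber sequence \cite{wa2,ba2}.

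\section{Weak maps}

Let $\mathcal X$ be a compactly generated $\infty$-category and $\mathcal X^\omega$ its subcategory of compact objects. For $X\in\mathcal X$, let $h_X$ be the presheaf of sets $[-,X]$ on $\Ho(\mathcal X^\omega)$.

\begin{df}
A \emph{weak map} $X\rightsquigarrow Y$ is a natural transformation $h_X\to h_Y$.
\end{df}

By a theorem of Adams (\cite{ad}, see also \cite{ne}), \emph{every weak map of spectra is induced by a map}. Two such maps differ by a phantom map, by definition of the latter. Since spheres are compact, an invertible weak map of spectra is induced by an equivalence.

\begin{lem}\label{fin}
A finitary functor $E:\mathcal X\to\mathcal Y$ between compactly generated $\infty$-categories extends to a functor between the categories of weak maps.
\end{lem}

\begin{pf}
For $B\in\mathcal Y^\omega$, consider the evaluation map
$$\int^{A\in\Ho(\mathcal X^\omega)}h_X(A)\times[B,EA]\longrightarrow[B,EX].$$
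It is bijective for compact $X$, by the Yoneda lemma. Both sides preserve filtered colimits in $X$, so it is always bijective. The left side is functorial in $h_X$ and natural in $B$.
\end{pf}

For $\C\in\Cat$, let $\Pi_\C$ be the presheaf $P\mapsto[P,\C]$ on finite posets. For $\C=LC$ this is $\Pi_C$.

We need to present $\infty$-categories functorially by posets. By a theorem of Joyal \cite{st}, the last vertex map from the category of simplices of a quasi-category $\C$ to $\C$ is a localization. Barwick and Kan construct a cofibrantly generated model structure on relative categories whose cofibrant objects are relative posets \cite[Thm.~6.1]{bk1}, and whose weak equivalences are the functors inducing equivalences of simplicial localizations \cite{bk2}. A functorial cofibrant replacement therefore gives a poset $\mathsf P(\C)$, a set of arrows $\mathsf W(\C)$ in it, and a map
$$\lambda_\C:\mathsf P(\C)\longrightarrow\C,$$
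all natural in $\C$, such that $\lambda_\C$ is the localization at $\mathsf W(\C)$.

\begin{prop}\label{posets}
Every natural transformation $\varphi:\Pi_\C\to\Pi_{\C'}$ extends uniquely to a weak map $\C\rightsquigarrow\C'$ in $\Cat$.
\end{prop}

\begin{pf}
For a finite full subposet $R\subset\mathsf P(\C)$, let $\lambda_R$ be the restriction of $\lambda_\C$, and let $\overline R$ be the localization of $R$ at its arrows in $\mathsf W(\C)$. Each $\overline R$ is compact, and $\C$ is their filtered colimit. Hence $h_\C=\colim_R h_{\overline R}$, and a weak map $\C\rightsquigarrow\C'$ is the same as a compatible family of elements of the sets $[\overline R,\C']$. Now $[\overline R,\C']$ is the subset of $[R,\C']$ consisting of the diagrams which invert the chosen arrows. So a weak map is determined by its values on the $\lambda_R$. This proves uniqueness.

An element of $\Pi_\C([1])$ is an invertible arrow exactly when it comes from $\Pi_\C([0])$. Thus $\varphi$ preserves invertible arrows, and $\varphi(\lambda_R)$ lies in $[\overline R,\C']$. These elements are compatible. They define a weak map $\psi$ with $\psi(\lambda_R)=\varphi(\lambda_R)$ for all $R$.

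It remains to show that $\psi(g)=\varphi(g)$ for any finite poset $Q$ and any $g:Q\to\C$. Since $Q$ is compact, there is a finite $R'\subset\mathsf P(Q)$ such that $\overline{R'}\to Q$ has a section up to homotopy. The restriction $\ell:R'\to Q$ of $\lambda_Q$ is then a monotone map for which $\ell^*:[Q,\C']\to[R',\C']$ is injective. The map $\mathsf P(g)$ restricts to a monotone map $m:R'\to R$ for some finite $R\subset\mathsf P(\C)$, and $g\ell=\lambda_Rm$. Both $\varphi$ and $\psi$ are natural for monotone maps, so
$$\ell^*\psi(g)=m^*\psi(\lambda_R)=m^*\varphi(\lambda_R)=\ell^*\varphi(g).$$
We conclude by the injectivity of $\ell^*$.
\end{pf}

By uniqueness, this extension respects composition and identities.

\section{$K$-theory and finite diagrams}

\begin{df}
For $\C,\C'\in\Rex$, a transformation $\varphi:\Pi_\C\to\Pi_{\C'}$ is \emph{exact} if it preserves the class of the zero object and the classes of cocartesian squares.
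\end{df}

\begin{lem}\label{auto}
Every isomorphism $\Pi_\C\cong\Pi_{\C'}$ is exact.
\end{lem}

\begin{pf}
Let $I$ be the empty category or the shape of a span. A cone $c:I\star\Delta^0\to\C$ is a colimit if and only if, for all $m\geq1$, every map $I\star\partial\Delta^m\to\C$ restricting to $c$ on $I\star\{0\}$ extends to $I\star\Delta^m$ \cite[\S\S1.2.12--1.2.13]{htt}. Restriction along an inclusion of simplicial sets is an isofibration. So the condition says that every element of $[I\star\partial\Delta^m,\C]$ which restricts to the class of $c$ comes from $[I\star\Delta^m,\C]$. This only involves $h_\C$, and by Proposition \ref{posets} our isomorphism extends to $h_\C\cong h_{\C'}$.
\end{pf}

Let $J$ be the category of \emph{marked posets}. An object is a finite poset $P$ with a set of marked elements and a set of marked monotone maps $[1]\times[1]\to P$. Morphisms are the monotone maps preserving marks. For $\C\in\Rex$ and $j\in J$ with underlying poset $P$, let
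$$N\C(j)\subset\Map(P,\C)$$
be the union of the components of diagrams which \emph{respect the marks}: marked elements go to zero objects, and marked squares to cocartesian squares. We obtain a functor $N:\Rex\to\PSh(J)$ to presheaves of spaces.

\begin{lem}\label{nerve}
The functor $N$ is fully faithful and has a left adjoint $\Lambda$. In particular $\Lambda N\simeq\mathrm{id}$.
\end{lem}

\begin{pf}
It preserves limits and filtered colimits, so it has a left adjoint by the adjoint functor theorem. Let $i:\Delta\to J$ send $[m]$ to $[m]$ without marks. Then $i^*N\C$ is the complete Segal space of $\C$. A poset is the colimit in $\Cat$ of its simplices, so $i_*i^*N\C'(j)\simeq\Map(P,\C')$. Thus $N\C'\to i_*i^*N\C'$ is objectwise an inclusion of components. It follows that $\Map(N\C,N\C')$ is a union of components of
$$\Map(i^*N\C,i^*N\C')\simeq\Map_{\Cat}(\C,\C'),$$
namely those of the functors which preserve diagrams respecting marks. These are the functors preserving zero objects and pushouts, that is, the morphisms of $\Rex$.
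\end{pf}

\begin{thm}\label{main}
Let $E:\Rex\to\Sp$ be finitary. Every exact $\varphi:\Pi_\C\to\Pi_{\C'}$ induces a map $E(\varphi):E(\C)\to E(\C')$, well defined modulo phantom maps. Modulo phantom maps, $E(\varphi)$ is functorial in $\varphi$, and equals $E(f)$ when $\varphi$ is induced by a morphism $f$ of $\Rex$. If $\Pi_\C\cong\Pi_{\C'}$, then $E(\C)\simeq E(\C')$.
\end{thm}

\begin{pf}
Let $U:\PSh(J)\to\Cat$ be the colimit preserving functor sending a marked poset to its underlying poset. It sends representables to compact objects, so it preserves compact objects. Its right adjoint takes $\C$ to the presheaf $j\mapsto\Map(Uj,\C)$, in which $N\C$ is a union of components. Hence, for compact $Y\in\PSh(J)$, the set $[Y,N\C]$ is a subset of $[UY,\C]$. It consists of the classes whose restriction along $Uy$ respects the marks of $j$, for every $j\in J$ and every $y:j\to Y$.

Extend $\varphi$ to a weak map by Proposition \ref{posets}. The resulting maps $[UY,\C]\to[UY,\C']$ are natural in $Y$, and they preserve these subsets because $\varphi$ is exact. So they define a weak map $N\C\rightsquigarrow N\C'$. Lemma \ref{fin}, applied to the finitary functor $E\Lambda$, gives a weak map
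$$E(\C)\simeq E\Lambda N\C\rightsquigarrow E\Lambda N\C'\simeq E(\C').$$
Each step is functorial in $\varphi$ and extends the usual action of morphisms of $\Rex$. Adams' theorem now provides $E(\varphi)$. If $\varphi$ is an isomorphism, then $\varphi$ and $\varphi^{-1}$ are exact by Lemma \ref{auto}, so $E(\varphi)$ is an equivalence.
\end{pf}

A finitary invariant of stable $\infty$-categories, such as nonconnective $K$-theory or $THH$, extends to $\Rex$ by composing with the finitary functor $\C\mapsto\colim(\C\xrightarrow{\Sigma}\C\xrightarrow{\Sigma}\cdots)$. So the theorem applies to it.

\begin{cor}\label{wald}
Let $C$ and $D$ be admissible Waldhausen categories. If $\Pi_C\cong\Pi_D$, and in particular if $\DD_C\simeq\DD_D$, then $K(C)\simeq K(D)$. A cocontinuous morphism $\DD_C\to\DD_D$ induces homomorphisms $K_i(C)\to K_i(D)$, which are functorial and depend only on its isomorphism class.
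\end{cor}

\begin{pf}
Apply Theorem \ref{main} to $LC$, $LD$ and $E=K$. A pseudonatural transformation $\DD_C\to\DD_D$ induces a natural transformation $\Pi_C\to\Pi_D$ depending only on its isomorphism class. This is exact if the morphism is cocontinuous. Finally, phantom maps vanish on homotopy groups.
\end{pf}

\section{Derivators and simplicial localization}

We now measure the difference between the hypotheses of Corollary \ref{wald} and an equivalence of localizations. There is none in the countable case.

\begin{prop}\label{count}
Let $\C$ and $\C'$ be quasi-categories with countably many simplices. If $\Pi_\C\cong\Pi_{\C'}$, then $\C\simeq\C'$.
\end{prop}

\begin{pf}
Write $\C=\bigcup B_i$ and $\C'=\bigcup B'_j$ as increasing unions of sequences of finite simplicial sets. Proposition \ref{posets} gives an isomorphism $\colim h_{B_i}\cong\colim h_{B'_j}$. Using it and its inverse alternately, we obtain a sequence
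$$B_{i_1}\to B'_{j_1}\to B_{i_2}\to B'_{j_2}\to\cdots$$
in $\Ho(\Cat)$, with increasing indices, in which each composite of two successive maps is the class of the inclusion. Up to equivalence, the colimit of a sequence depends only on the homotopy classes of its maps. So both $\C$ and $\C'$ are colimits of this sequence.
\end{pf}

\begin{ex}\label{matrix}
\emph{For an infinite set $I$, let $A_I=\bigotimes_{i\in I}M_2(\mathbb Q)$. By Morita equivalence, $\Perf(A_I)$ is a filtered colimit of copies of $\Perf(\mathbb Q)$, along iterates of $X\mapsto X\oplus X$. Hence $\Pi_{\Perf(A_I)}(P)$ is the commutative monoid $\Pi_{\Perf(\mathbb Q)}(P)$ with multiplication by $2$ inverted, whatever $I$ is. But the homotopy category has countable sets of morphisms only when $I$ is countable.}
\end{ex}

To obtain equivalent derivators we use a flat module of large projective dimension. Such modules also lie behind the failure of Adams' theorem in derived categories \cite{ckn}.

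\begin{thm}\label{phantom}
There are inequivalent small stable $\infty$-categories $\C$ and $\C'$ whose derivators $I\mapsto\Ho(\Fun(I,\C))$ and $I\mapsto\Ho(\Fun(I,\C'))$ on finite direct categories are pseudonaturally equivalent.
\end{thm}

\begin{pf}
Let $A$ be a valuation ring containing a field $k$, with an ideal $N$ generated by $\aleph_2$ elements and no fewer. One can take generalized power series over an ordered group containing a decreasing $\omega_2$-sequence of positive elements. By Osofsky's theorem \cite{os}, such an ideal has projective dimension $3$. Choose a module $M$ and $0\neq e\in\mathrm{Ext}^3_A(N,M)$. We enlarge $M$ by a free summand of rank $\kappa>|A|$, on which $e$ has zero component. Let $X_e$ be the cofiber of $e:N[-1]\to M[2]$ in the derived $\infty$-category $D(A)$, and let $X_0=N\oplus M[2]$ be the cofiber of the zero map.

For $X\in D(A)$, let $\C_X$ be the stable $\infty$-category of triples
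$$(P,V,f),\qquad P\in\Perf(A),\quad V\in\Perf(k),\quad f:P\to V\otimes_kX.$$
Since each $P$ is compact, $X\mapsto\C_X$ is a finitary functor. We take $\C=\C_{X_e}$ and $\C'=\C_{X_0}$.

\smallskip

\emph{The derivators are equivalent.} Let $\mathcal E\subset\Fun([1],D(A))$ be the full subcategory of arrows $N'[-1]\to M'[2]$, with $N'$ finitely generated free and $M'$ any module. Consider the functor from $\mathcal E$ to the ordinary category of such pairs $(N',M')$. It is essentially surjective. On mapping spaces, its fibers are path spaces in
$$\Map(N'[-1],M''[2])=K(\mathrm{Hom}(N',M''),3),$$
so they are nonempty and simply connected. Hence it identifies $\h_2\mathcal E$ with the category of pairs.

Prederivators, pseudonatural transformations and invertible modifications form a $(2,1)$-category. So the functor sending an object of $\mathcal E$ with cofiber $X$ to the derivator of $\C_X$ factors through $\h_2\mathcal E$.

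Now $N$ is the directed union of the nonzero principal ideals $N_\alpha$ it contains. Restricting $e$ and $0$ to the $N_\alpha$ gives two directed diagrams in $\mathcal E$, with the same underlying diagram of pairs. The two associated diagrams of prederivators are therefore equivalent. For finite direct $I$, the functor $\Ho(\Fun(I,-))$ preserves filtered colimits. So the colimits of these two diagrams are the derivators of $\C$ and $\C'$.

\smallskip

\emph{The $\infty$-categories are not equivalent.} Let $X$ be $X_e$ or $X_0$. For objects $Z=(P,V,f)$ and $Z'=(P',V',f')$ of $\C_X$ there is a fiber sequence
$$\map(Z,Z')\to\map(P,P')\times\map(V,V')\to\map(P,V'\otimes_kX).$$
The homotopy groups of the middle term have cardinality at most $|A|$, and $X$ has the summand $A^{(\kappa)}[2]$. Thus $\pi_*\map(Z,Z')$ has cardinality at least $\kappa$ if and only if $P\neq0$ and $V'\neq0$.

Suppose $\Phi:\C\to\C'$ is an equivalence, and put $a=(A,0,0)$ and $b=(0,k,0)$. The criterion, applied to the pairs $(a,b)$, $(a,a)$ and $(b,b)$, shows that $\Phi a=(P,0,0)$ and $\Phi b=(0,V,0)$. Moreover $\map(P,P)\simeq\map(a,a)=A$ is discrete. As $A$ is local, we may represent $P$ by a minimal complex of free modules, with extreme degrees $i\leq j$. Nakayama's lemma gives $\pi_{i-j}\map(P,P)\neq0$, so $i=j$ and $P$ is a shifted free module. Consequently
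$$\map(\Phi a,\Phi b)=\map(P,V\otimes_kX_0)[-1]$$
is a direct sum of shifts of discrete modules over $\map(P,P)$. The same must hold for the $A$-module $\map(a,b)=X_e[-1]$. This contradicts $e\neq0$.
\end{pf}

\section{Homotopy $n$-categories}\label{sn}

Throughout this section $n\geq2$. A square in $\C\in\Rex$ with last vertex $Y$ is cocartesian if and only if, for all $Z$, the set $[Y,Z]$ maps bijectively to $\pi_0$ of the homotopy pullback of the three other mapping spaces into $Z$. This condition only involves $\h_2\C$, and every square in $\h_n\C$ lifts to $\C$. So any equivalence of homotopy $n$-categories preserves the distinguished squares of \cite{ra}.

\begin{thm}\label{kn}
There are small stable $\infty$-categories $\C$ and $\C'$ with $\h_n\C\simeq\h_n\C'$, with equivalent triangulated homotopy categories, and with $K_n(\C)\not\cong K_n(\C')$.
\end{thm}

As in \cite{sch}, the examples are singularity categories of square-zero extensions of a field. The use of Hochschild classes of a function field to change an enhancement comes from Rizzardo and Van den Bergh \cite{rv}.

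Let $F=\F_2(y_1,\dots,y_{n-1},x_1,x_2,\dots)$, and let $a_1,a_2,\dots$ be a list of all its elements. Define derivations of $F$ by $\partial_i=y_i\,\partial/\partial y_i$ for $i<n$, and by $\partial_n(y_i)=0$, $\partial_n(x_j)=a_jx_j$. Put
$$\gamma_1=\partial_1\cup\dots\cup\partial_n\in HH^n(F/\F_2,F).$$
A class $\gamma$ in this group gives a map of differential graded $\F_2$-algebras $F\to F\oplus F[n-1]$. Let $A=A_\gamma$ be its homotopy pullback along the trivial section. This is a square-zero extension $\rho:A\to F$ whose fiber is the bimodule $F[n-2]$ \cite[\S7.4.1]{ha}. For $n=2$ it is an ordinary ring. Let $D^b(A)$ consist of the right modules whose total homotopy has finite length, and put
$$\C_\gamma=D^b(A_\gamma)/\Perf(A_\gamma).$$
We shall take $\C=\C_0$ and $\C'=\C_{\gamma_1}$.

\begin{lem}
Up to equivalence, neither $\h_n\C_\gamma$ nor the triangulated category $\Ho(\C_\gamma)$ depends on $\gamma$.
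\end{lem}

\begin{pf}
Put $d=n-1$. There is a cofiber sequence $A\to F\xrightarrow{t}F[d]$. Left multiplication by $\pi_0A$ acts on it, so $t$ commutes with the scalars in $F$. The spectrum $\map_A(F,F)$ has no positive homotopy, and maps onto $\map_A(A,F)=F$ on $\pi_0$. The long exact sequence then gives $\pi_*\map_A(F,F)=F[t]$.

In $\mathrm{Ind}\,D^b(A)$, the colimit of $F\to F[d]\to F[2d]\to\cdots$ is right orthogonal to $\Perf(A)$, and the fiber of the map from $F$ to it lies in $\mathrm{Ind}\,\Perf(A)$. Therefore
$$\pi_*\map_{\C_\gamma}(F,F)=F[t^{\pm1}].$$
This is a graded field, and $F$ generates $\C_\gamma$. So $\Ho(\C_\gamma)$ is the category of finitely generated graded $F[t^{\pm1}]$-modules, and its triangles are the sums of trivial ones.

Let $G=\bigoplus_{i=0}^{d-1}F[i]$. Then $\h_n\C_\gamma$ is the $\infty$-category of finitely generated projective modules over $B=\tau_{\leq d}\tau_{\geq0}\map(G,G)$. Restriction along $\rho$ is an exact functor $\Perf(F)\to\C_\gamma$, which gives a ring map $F^d\to B$. The graded ring $\pi_*B$ is the path algebra over $F$ of the cyclic quiver with $d$ vertices and arrows of degree $1$, truncated above degree $d$.

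The $F^d$-bimodule $\tau_{\geq1}B$ is the sum of its components between pairs of vertices. The lengths of paths between two given vertices are congruent modulo $d$, so each component has a single homotopy group. Hence $(\pi_1B)[1]$ is a direct summand of $\tau_{\geq1}B$. The resulting map from the tensor algebra
$$T_{F^d}\big((\pi_1B)[1]\big)\longrightarrow B$$
is an isomorphism on $\pi_i$ for $i\leq d$. So $B$ is the $d$-truncation of a ring which does not depend on $\gamma$.
\end{pf}

Let $\mathcal F$ be the fiber of $\rho_*:K(A)\to K(F)$. We use the computation of its first homotopy group: $\pi_i\mathcal F=0$ for $i<n-1$, and
$$\pi_{n-1}\mathcal F\cong HH_0(F,F)=F.$$
The isomorphism is given by the trace of matrices. Thus the map to $\Omega^\infty\mathcal F$ from the fiber $K(F,n-1)$ of $BGL_1(A)\to BF^\times$ is an isomorphism on $\pi_{n-1}$. For $n\geq3$ this is \cite[Prop.~1.2]{wa1}. For $n=2$ it is the classical formula $K_1(A,I)=GL(I)/[GL(A),GL(I)]$, with $I=\ker\rho$.

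\begin{lem}\label{onto}
For $\gamma=\gamma_1$, the boundary map $\delta:K_n(F)\to\pi_{n-1}\mathcal F=F$ is surjective.
\end{lem}

\begin{pf}
The composite
$$\Sigma^\infty_+BF^\times\to K(F)\to\Sigma\mathcal F\to F[n]$$
is a class $c\in H^n(F^\times;F)$. By naturality of the primary obstruction, $c$ is the $k$-invariant of $BGL_1(A)\to BF^\times$. Applying $BGL_1$ to the pullback defining $A$ identifies this $k$-invariant with the image of $\gamma$ under
$$HH^n(F,F)\to HH^n(\F_2[F^\times],F)=H^n(F^\times;F).$$
So $c$ is the cup product of the homomorphisms $g\mapsto\partial_i(g)/g$. Its value on the torus $T^n\to BF^\times$ given by elements $g_1,\dots,g_n$ is $\det(\partial_i(g_l)/g_l)$. For $(y_1,\dots,y_{n-1},x_j)$ this is $a_j$. The top cell of a torus splits off stably, so this value lies in the image of $\delta$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{kn}]
Restriction $\Perf(F)\to D^b(A)$ is an equivalence on $K$-theory, by the theorem of the heart \cite{ba1} and, for $n=2$, d\'evissage. A perfect module $P$ sits in a natural cofiber sequence
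$$P\otimes_AF[n-2]\to P\to P\otimes_AF.$$
By additivity, the localization sequence becomes
$$K(A)\xrightarrow{\ \varepsilon\rho_*\ }K(F)\longrightarrow K(\C_\gamma),\qquad\varepsilon=1+(-1)^n.$$
For $\gamma=0$ the map $\rho$ has a section, so
$$K(\C_0)\simeq\mathrm{cofib}(\varepsilon:K(F)\to K(F))\oplus\Sigma\mathcal F.$$
By the theorem of Geisser and Levine \cite{gl}, the $K$-groups of a field of characteristic $2$ have no $2$-torsion.

Suppose $n$ is odd, so that $\varepsilon=0$. Then $K_n(\C_0)$ contains $F$ and has $2$-torsion. For $\gamma=\gamma_1$, Lemma \ref{onto} gives $K_{n-1}(A)\cong K_{n-1}(F)$. So $K_n(\C_{\gamma_1})$ is an extension of $K_{n-1}(F)$ by $K_n(F)$, and has no $2$-torsion.

Suppose $n$ is even, so that $\varepsilon=2$. Then $K_n(\C_0)=K_n(F)/2\oplus F$ is killed by $2$. On the other hand, $K_n(\C_{\gamma_1})$ contains $K_n(F)/2\ker\delta$. Choose $z$ with $\delta z\neq0$. As $K_n(F)$ has no $2$-torsion, $2z\notin2\ker\delta$. So $K_n(\C_{\gamma_1})$ is not killed by $2$.
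\end{pf}

\section{Triangulated categories and $K_1$}

\begin{thm}\label{k1}
There are small stable $\infty$-categories $\C$ and $\C'$ such that $\Ho(\C)$ and $\Ho(\C')$ are equivalent as triangulated categories and $K_1(\C)\not\cong K_1(\C')$.
\end{thm}

We first construct autoequivalences which are trivial on the triangulated category but not on $K_1$, and then use them to modify a colimit. That $K_1$ of a model can be larger than the $K_1$ built from its triangles was shown in \cite{mtw}.

Let $p$ be an odd prime and $V=\F_p[[x]]$. Put
$$S_j=\{(f,g)\in V\times V: f\equiv g \bmod x^j\},\qquad S=S_p\cong\F_p[[x,y]]/(y(y-x^p)),$$
where $x=(x,x)$ and $y=(0,x^p)$. Let $\mathcal D_p=D^b(\mathrm{mod}\,S)/\Perf(S)$. Since $S$ is Gorenstein, $\Ho(\mathcal D_p)$ is the stable category of \emph{lattices}, the finitely generated $S$-modules which are free over $V$ \cite{bu}.

Put $u=1+x^{p-1}$. The substitution $x\mapsto ux$ on both factors is an automorphism $\sigma$ of $S$, with $\sigma(y)=u^py$. It induces mutually inverse autoequivalences $\sigma^*$ and $\sigma_*$ of $\mathcal D_p$, by restriction and extension of scalars.

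\begin{lem}\label{trivial}
On $\Ho(\mathcal D_p)$, the triangulated functor $\sigma_*$ is isomorphic to the identity.
\end{lem}

\begin{pf}
It suffices to treat $\sigma^*$. Let $N_1=V\times0$ and $N_2=0\times V$. A lattice is a fiber product $L_1\times_TL_2$, where $L_1$ and $L_2$ are its free images on the two branches and $T$ is a common quotient killed by $x^p$. Decompose $T$ into cyclic modules, and each $L_i\to T$ into a projective cover and a zero map. This shows that every lattice is stably a direct sum of the \emph{basic} lattices $N_1,N_2,S_1,\dots,S_{p-1}$. We note three facts.
\begin{enumerate}
\item[(a)] $x^{p-1}$ is stably zero on each $S_j$, because $x^{p-1}S_j\subset S\subset S_j$.
\item[(b)] $x^p$ is stably zero on each $N_i$, because it factors through $S$.
\item[(c)] $\mathrm{End}_S(N_i)=V$, and there are no nonzero maps between $N_1$ and $N_2$.
\end{enumerate}

The ring $S$ is the completion of a graded ring, with $\deg x=1$ and $\deg y=p$, and $\sigma(s)=u^{\deg s}s$ for homogeneous $s$. Call a lattice graded if it is given as the completion of a graded one. The basic lattices are graded by the degree in $x$. For graded $L$, the formula $\theta_L(m)=u^{\deg m}m$ defines an isomorphism $\theta_L:L\to\sigma^*L$. If $g:L\to L'$ is homogeneous of degree $w$, then
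\begin{equation}\label{theta}
\theta_{L'}\,g=u^w\,g\,\theta_L.
\end{equation}
Every stable map between graded lattices is a finite sum of homogeneous ones, since stable Hom groups have finite length.

For a homogeneous map $g$ of degree $w$ between basic lattices, $(u^w-1)g$ is stably zero. If the source or target is some $S_j$, this follows from (a). Otherwise (c) reduces us to $g=x^w$ on $N_i$; then either $w=0$, or $x^{p-1}g$ is stably zero by (b). So $\theta$ is natural on basic lattices, and it extends uniquely to an isomorphism $\eta:\mathrm{id}\to\sigma^*$ of additive functors on the stable category.

It remains to see that $\eta$ commutes with the syzygy functor $\Omega$. By (\ref{theta}), $\theta$ is natural for maps of degree $0$. Applying it to a graded presentation gives $\Omega\theta_L=\theta_{\Omega L}$, where $\Omega L$ is the graded syzygy. So we must check that $\theta_{\Omega L}=\eta_{\Omega L}$ for basic $L$.

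If $L=S_j$, then $x^{p-1}$ is stably zero on $\Omega L$. By (\ref{theta}), $\theta_{\Omega L}$ is then compatible with all stable maps to basic lattices, and so equals $\eta_{\Omega L}$. If $L=N_1$, then $\Omega L=x^pN_2$, which is isomorphic to $N_2$ by a map of degree $p$. The discrepancy is $u^p-1=x^{p(p-1)}$, which is stably zero by (b). The case $L=N_2$ is symmetric.
\end{pf}

\begin{lem}\label{moves}
There is $z_p\in K_1(\mathcal D_p)$ such that $\sigma_*z_p-z_p$ is not divisible by $p$.
\end{lem}

\begin{pf}
The map $K_0(S)\to G_0(S)$ is injective, so $K_1(\mathcal D_p)$ is the cokernel of $S^\times=K_1(S)\to G_1(S)$. Let $Q=\F_p((x))\times\F_p((x))$ be the total ring of fractions. Localization gives a $\sigma$-equivariant homomorphism
$$\chi:K_1(\mathcal D_p)\to Q^\times/S^\times\cong\Z^2\times(V/x^p)^\times,$$
where a pair of units $(f,g)$ corresponds to $f/g$ in the last factor. The boundary $K_1(Q)\to G_0(\F_p)=\Z$ is the sum of the two valuations. So there is $z_p$ with $\chi(z_p)=(x,x^{-1})$. Then $\chi(\sigma_*z_p-z_p)=(u,u^{-1})$ corresponds to $u^2=1+2x^{p-1}$. This is not a $p$-th power, as the $p$-th powers in $(V/x^p)^\times$ are the constants.
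\end{pf}

\begin{pf}[Proof of Theorem \ref{k1}]
Let $\mathcal E=\prod_p\mathcal D_p$, the product over the odd primes $p_1<p_2<\cdots$, and let $\iota_p$ be the inclusion of a factor. Define exact endofunctors of $\mathcal E$ by
$$T_p(X)=X^{\oplus p}\oplus\iota_p(X_p\oplus\Sigma X_p),\qquad T'_p(X)=X^{\oplus p}\oplus\iota_p(\sigma_*X_p\oplus\Sigma X_p).$$
Let $\C$ be the colimit of $\mathcal E\xrightarrow{T_{p_1}}\mathcal E\xrightarrow{T_{p_2}}\cdots$, and let $\C'$ be the colimit formed with the $T'_{p_i}$. Homotopy categories commute with products and sequential colimits. By Lemma \ref{trivial}, $T_p$ and $T'_p$ induce isomorphic triangulated functors on $\Ho(\mathcal E)$. So $\Ho(\C)\simeq\Ho(\C')$ as triangulated categories.

By Kasprowski and Winges \cite{kw}, the $K$-theory of stable $\infty$-categories commutes with products, so $K_1(\mathcal E)=\prod_pK_1(\mathcal D_p)$. The functor $T_p$ acts on this group as multiplication by $p$. Hence every element of $K_1(\C)$ is divisible by all but finitely many primes.

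The functor $T'_p$ acts as $p+\sigma_*-1$ on the factor $K_1(\mathcal D_p)$, and as $p$ on the others. Consider $z=(z_p)_p$ in the first copy of $K_1(\mathcal E)$, and fix $p=p_i$. After $j\geq i$ steps, its $p$-th coordinate is
$$m\,(pz_p+\sigma_*z_p-z_p),\qquad m=\prod_{l\leq j,\ l\neq i}p_l.$$
Since $m$ is prime to $p$, this is not divisible by $p$, by Lemma \ref{moves}. So the image of $z$ in $K_1(\C')$ is divisible by no odd prime, and the two groups are not isomorphic.
\end{pf}

\section{Final comments}

\textbf{The comparison conjecture.} For a Waldhausen category $C$ of bounded complexes in an exact category, the $K$-theory space of its derivator is
$$K(\DD_C)\simeq\Omega|\mathrm{iso}\,\Ho(S_\bullet C)|.$$
The functors $wS_mC\to\mathrm{iso}\,\Ho(S_mC)$ induce a loop map $\mu:K(C)\to K(\DD_C)$, and $K(C)$ is the Quillen $K$-theory of the exact category (see \cite[\S\S1--2]{mr1}). The first conjecture of \cite{mal}, which is the one discussed in \cite[\S7]{tv}, asserts that $\mu$ is an equivalence.

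\begin{prop}\label{malt}
Let $C$ be the category of bounded complexes of finitely generated free $\Z/4$-modules. Then $K_2(C)=\Z/2$ and $K_2(\DD_C)=0$.
\end{prop}

\begin{pf}
Put $R=\Z/4$. The group $K_2(R)$ has order $2$ and is generated by the symbol $\{-1,-1\}$ \cite{ds}. Consider the complex
$$X=(R\xrightarrow{2}R\xrightarrow{2}R)$$
in degrees $2,1,0$, with its commuting automorphisms $v=(-1,-1,1)$ and $w=(1,-1,-1)$. We have $v-1=(2,2,0)$ and $w-1=(0,2,2)$. These are null-homotopic, the homotopies being the identity maps $X_1\to X_2$ and $X_0\to X_1$ respectively.

The action of $\Z^2$ on $X$ gives a map $T^2\to|wC|\to K(R)$. Let $\alpha$ and $\beta$ be the classes, in the ring $[T^2,K(R)]$, obtained by pulling back $-1\in K_1(R)$ along the two projections to the circle. By additivity, the class of our map is the alternating sum of the classes of the three terms of $X$:
$$(1+\alpha)-(1+\alpha)(1+\beta)+(1+\beta)=1-\alpha\beta.$$
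Here $\alpha\beta$ is the pullback of $\{-1,-1\}$ along the collapse map $T^2\to S^2$.

The composite with $\mu$ factors through $|\mathrm{iso}\,\Ho(C)|$. There it is constant, because $v$ and $w$ are the identity in $\Ho(C)$. So $\mu(\alpha\beta)=0$. The group $\pi_2$ of a loop space $Y$ injects into $[T^2,Y]$, since the suspension of $T^2$ splits. Thus $\mu$ vanishes on $K_2(R)$. Finally $\mu$ is $2$-connected \cite{ra}, hence surjective on $\pi_2$.
\end{pf}

In particular the connectivity estimate of \cite{ra} for $\mu$ is optimal even for exact categories.

\medskip

\textbf{Functoriality.} Corollary \ref{wald} is consistent with the obstructions of \cite[\S7]{tv} and \cite{mr2}. These concern homotopy coherent functors on the $2$-category of derivators, and show that Waldhausen's $K$-theory is not one. Theorem \ref{main} gives a functor with values in the homotopy category of spectra modulo phantom maps. It recovers the spectrum $K(C)$ up to equivalence and the $K$-groups functorially, but not the action on $K(C)$ of the whole space of self-equivalences of $L^HC$.

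\end{document}
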